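# The spectrum of the p-Laplacian need not be discrete, even on a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer in the negative the question whether the Dirichlet $p$-Laplacian on a bounded domain has discrete spectrum. For every $1<p<2$ and $N\ge3$, the spectrum on the ball of $\mathbb R^N$ has infinitely many accumulation points. We also construct bounded domains with non-discrete spectrum in the plane for every $1<p<2$, and in $\mathbb R^N$ whenever $2<p\le N-1$.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a bounded domain (a connected open set) and let $1<p<\infty$. The spectrum $\Sigma_p(\Omega)$ is the set of $\lambda$ for which
$$-\Delta_pw=\lambda|w|^{p-2}w,\qquad w\in W^{1,p}_0(\Omega),$$
has a nonzero weak solution. It is discrete if $p=2$ or $N=1$. Whether it is discrete in general is a long-standing problem; see [Li2] for background. As Bobkov [Bo] puts it in 2026, "neither its discreteness nor even a countability is known".

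### Previous results

- The first eigenvalue $\lambda_1$ is isolated [An, Li1]. Ljusternik–Schnirelmann (LS) theory gives a sequence of eigenvalues tending to infinity.
- Binding and Rynne [BR] found arbitrarily many non-LS eigenvalues for periodic and Neumann problems with a suitable weight or potential.
- Brasco and Franzina [BF] found non-discrete spectra for a different problem, with right-hand side $|w|^{q-2}w$ and $q<p$, on disconnected sets.
- For the problem above, Bobkov [Bo] obtained the first non-LS eigenvalue, for $p>2$ close to $2$ and rectangles close to a square.

### New results

Let $(r,\theta)$ be polar coordinates in the $(x_1,x_2)$-plane, and call $Z=\{r=0\}\subset\mathbb R^N$ the *axis*. For an integer $m\ge2$ let $W=\{r>0,\ 0<\theta<\pi/m\}$. Let $G_m$ be the group of order $2m$ generated by the reflections in the two faces of $W$.

**Theorem 1.** *Let $1<p<2$ and $N\ge3$, and suppose that*
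$$\Big(1-\frac1m\Big)^2>\frac{p^2(p-1)}{2(p^2-2p+2)}.\tag{1}$$
*Let $\Omega$ be any bounded $G_m$-invariant domain that meets $Z$. Then $\lambda_1(\Omega\cap W)$ belongs to $\Sigma_p(\Omega)$ and is the limit of a strictly increasing sequence in $\Sigma_p(\Omega)$.*

The right side of (1) is less than $p^2/4$, so (1) holds for all $m\ge2/(2-p)$. For a ball $B$ centred at $0$ we have $\lambda_1(B\cap W)\to\infty$ as $m\to\infty$. This gives:

**Corollary.** *For $1<p<2$ and $N\ge3$, the spectrum of the ball has infinitely many accumulation points.*

Taking $m=4$ shows that the spectrum of the cube is not discrete for $1<p\le3/2$ and $N\geq 3$.

**Theorem 2.** *If $2<p\le N-1$, there is a bounded domain $\Omega\subset\mathbb R^N$ such that $\Sigma_p(\Omega)$ is not discrete.*

**Theorem 3.** *If $1<p<2$, there is a bounded domain $\Omega\subset\mathbb R^2$ such that $\Sigma_p(\Omega)$ is not discrete.*

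Thus there are counterexamples in every dimension $N\ge2$, and there are counterexamples for every $p\ne2$. Each has infinitely many non-LS eigenvalues in a bounded interval. We do not decide countability, the range $p>\max\{2,N-1\}$, or the cases of the disc and of balls with $p>2$.

### The idea

Mihăilescu and Rădulescu [MR] study $-\Delta_{p(x)}u=\lambda|u|^{q(x)-2}u$. Their key step is to take a bump $\varphi$ equal to $1$ on a region where the exponent of the potential term is smaller than that of the gradient term. The energy of $t\varphi$ is then at most $Ct^s-ct^q$ with $q<s$. It is negative for small $t$, however small the region is.

Our equation has only one exponent. However, if we expand the energy around an eigenfunction $u$ that vanishes to a high order $k$ on $Z$, two different effective exponents appear. They are $p+2/k$ for the potential term and $p+2/(k-1)$ for the gradient term. So the argument of [MR] applies at every point of the axis. A Borsuk–Ulam argument in the spirit of Clark [Cl] turns infinitely many disjoint bumps into infinitely many eigenvalues.

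## 2. Preliminaries

We write $B_R=B(0,R)$, $\langle f\rangle_A$ for the mean of $f$ over $A$, and $\mathcal R(w)=\|\nabla w\|_p^p/\|w\|_p^p$. The unit vector in the $(x_1,x_2)$-plane that bisects $W$ is denoted by $e$.

### Standard estimates

We use the following facts about $-\Delta_pv=\mu|v|^{p-2}v$, $\mu\ge0$, in a ball $B_{2R}$ [Tr, To]. The constants depend only on $N$, $p$, an upper bound for $\mu R^p$, and the exponent $s$ where it occurs.

- **(E1)** Nonnegative solutions satisfy $\sup_{B_R}v\le C\inf_{B_R}v$.
- **(E2)** Nonnegative subsolutions satisfy $\sup_{B_R}v\le C\langle v^s\rangle_{B_{2R}}^{1/s}$ for every $s>0$, and $\int_{B_R}|\nabla v|^p\le CR^{-p}\int_{B_{2R}}v^p$. This applies to the positive and negative parts of a solution.
- **(E3)** Solutions satisfy $\sup_{B_R}|\nabla v|\le CR^{-1}\sup_{B_{2R}}|v|$. Bounded families of solutions are precompact in $C^1_{\rm loc}$.

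Suppose that $v$ is a positive solution, with $\mu\le1$, in a convex open set $Q$ satisfying $B(y,b)\subset Q\subset B_R$. A Harnack chain along the segment $[x,y]$ gives
$$v(x)\le C\operatorname{dist}(x,\partial Q)^{-\beta}\,v(y),\qquad x\in Q,\tag{2}$$
where $C,\beta>0$ depend only on $N,p,b,R$.

### The symmetric setting

Let $\Omega$ be a bounded $G_m$-invariant domain and put $\omega=\Omega\cap W$. The set $\omega$ is connected: a path in $\Omega$ can be folded into $\overline W$ by reflections and then shifted slightly in the direction $e$. Put
$$\lambda_*=\lambda_1(\omega),\qquad J(w)=\int_\Omega\big(|\nabla w|^p-\lambda_*|w|^p\big).$$
Let $X\subset W_0^{1,p}(\Omega)$ be the space of functions invariant under rotation by $2\pi/m$. Let $\sigma$ be the reflection $x_2\mapsto-x_2$, and define an involution of $X$ by $\tau w=-w\circ\sigma$.

The fixed points of $\tau$ form the range of the projection $\mathcal Aw=\frac1{2m}\sum_{g\in G_m}(\det g)\,w\circ g$. If $\varphi\in C_c^\infty(\Omega)$, then $\mathcal A\varphi$ vanishes on $\partial\omega$. By density, every fixed point restricts to an element of $W_0^{1,p}(\omega)$. Hence
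$$w\in X\setminus\{0\},\quad\tau w=w\quad\Longrightarrow\quad\mathcal R(w)\ge\lambda_*.\tag{3}$$

Throughout, $u$ denotes a positive first eigenfunction of $\omega$, extended to $\Omega$ by odd reflections, as in [ADS]. We have $J'(u)\varphi=J'(u)\mathcal A\varphi=0$ for all test functions $\varphi$. So $u$ is an eigenfunction of $\Omega$ with eigenvalue $\lambda_*$. Moreover $\tau u=u$ and $J(u)=0$.

**Lemma 4.** *Suppose that $\Sigma_p(\Omega)\cap[a,\lambda_*)=\emptyset$ for some $a<\lambda_*$. Let $K\subset\{w\in X:J(w)<0\}$ be compact. There is a homotopy $\Gamma_t$, $0\le t\le1$, of $X\setminus\{0\}$ that commutes with $\tau$ and satisfies $\Gamma_0=\mathrm{id}$, $\mathcal R\circ\Gamma_t\le\mathcal R$, and $\mathcal R<a$ on $\Gamma_1(K)$.*

*Proof.* We use inverse iteration (compare [HL]). Put $Tw=(-\Delta_p)^{-1}(\mathcal R(w)|w|^{p-2}w)$. This map is continuous and homogeneous of degree one, preserves $X$, and commutes with $\tau$. The function $Tw$ is the unique minimizer of the strictly convex functional
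$$F_w(v)=\|\nabla v\|_p^p-\mathcal R(w)\int\big(|w|^p+p|w|^{p-2}w(v-w)\big).$$
We have $F_w(v)\ge\|\nabla v\|_p^p-\mathcal R(w)\|v\|_p^p$ and $F_w(w)=0<F_w(0)$. Therefore the segment $[w,Tw]$ avoids $0$, and $\mathcal R\le\mathcal R(w)$ on it. Also $\mathcal R(Tw)<\mathcal R(w)$ unless $Tw=w$, in which case $w$ is an eigenfunction.

Let $w_j=T^jw/\|T^jw\|_p$ and $\lambda=\lim\mathcal R(w_j)$. A subsequence of $w_j$ converges in $L^p$. Along it, $Tw_j$ converges in $W^{1,p}_0$ to some $w_\infty\neq0$. Then $\mathcal R(w_\infty)=\lambda=\mathcal R(Tw_\infty)$, so $\lambda\in\Sigma_p(\Omega)$.

For $w\in K$ this forces $\lambda<a$. By compactness and monotonicity, $\mathcal R<a$ on $T^jK$ for some $j$. Let $\Gamma$ follow the segments through $w,Tw,\dots,T^jw$. ∎

**Proposition 5.** *Suppose there are infinitely many $G_m$-invariant functions $\varphi_j\in W_0^{1,p}(\Omega)$, with disjoint supports, such that for each $j$ we have $J(u+t\varphi_j)<0$ for all small $t\neq0$. Then $\Sigma_p(\Omega)$ meets $[a,\lambda_*)$ for every $a<\lambda_*$.*

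*Proof.* The set $\{w\in X:\|w\|_p=1,\ \mathcal R(w)\le a\}$ is compact in $L^p$. By (3), $w-\tau w\ne0$ on it. So there are finitely many $g_1,\dots,g_d\in L^{p'}$ such that the linear map
$$F(w)=\Big(\int g_i\,(w-\tau w)\Big)_{i=1}^d$$
does not vanish on $\{w\in X\setminus\{0\}:\mathcal R(w)\le a\}$. Note that $F\circ\tau=-F$.

For $\xi\in S^d$ put $w_\xi=u+t\sum_{j=1}^{d+1}\xi_j\varphi_j$, with $t>0$ small. Then $\tau w_\xi=w_{-\xi}$. Since the supports are disjoint and $J(u)=0$,
$$J(w_\xi)=\sum_jJ(u+t\xi_j\varphi_j)<0.$$
If $[a,\lambda_*)$ contained no eigenvalue, Lemma 4 would give an odd continuous map $\xi\mapsto F(\Gamma_1w_\xi)$ from $S^d$ to $\mathbb R^d\setminus\{0\}$. This contradicts the Borsuk–Ulam theorem. ∎

## 3. Proof of Theorem 1

In this section $1<p<2$, condition (1) holds, and $\Omega$ meets $Z$. Lemmas 6 and 7 hold for all $N\ge2$. We need two known results.

**Homogeneous solutions** ([Ar]; see [LS, Section 3]). There is a positive $p$-harmonic function $h=r^kf(\theta)$ in $W$ that vanishes continuously on $\partial W$. The exponent is the root $k>1$ of
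$$\frac{(k-1)^2}{k^2+\frac{2-p}{p-1}k}=\Big(1-\frac1m\Big)^2.$$
The left side increases with $k$, and at $k=2/(2-p)$ it equals the right side of (1). So (1) says exactly that
$$p+2/k<2.\tag{4}$$
We normalize $h(e)=1$ and extend $h$ by odd reflections. Then $\nabla h\ne0$ off $Z$, by homogeneity inside $W$ and by Hopf's lemma on its faces.

**Boundary Harnack principle** ([LN, Theorem 2]). Let $Q$ be a bounded Lipschitz domain, $x_0\in\partial Q$, and $\delta>0$ small. Let $h_1,h_2$ be positive $p$-harmonic functions in $Q\cap B(x_0,2\delta)$ that vanish continuously on $\partial Q\cap B(x_0,2\delta)$. Then
$$\Big|\log\frac{h_1(x)}{h_2(x)}-\log\frac{h_1(y)}{h_2(y)}\Big|\le C\Big(\frac{|x-y|}\delta\Big)^\alpha,\qquad x,y\in Q\cap B(x_0,\delta/C),$$
with $C,\alpha>0$ independent of $h_1,h_2$.

Apply this in $W\cap B_1$ to dilates $h_i(R\,\cdot)$ and let $R\to\infty$. It follows that every positive $p$-harmonic function in $W$ vanishing continuously on $\partial W$ is a multiple of $h$.

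**Lemma 6.** *Let $K\subset Z\cap\Omega$ be compact, and put $M_z(r)=u(z+re)$. As $r\to0$, we have $u(z+r\,\cdot)/M_z(r)\to h$ in $C^1_{\rm loc}(\mathbb R^N)$, uniformly in $z\in K$.*

*Consequently, at points with projection $z\in K$ onto the axis and small distance $r>0$ from it,*
$$|u|\asymp M_z(r)|\sin m\theta|,\qquad|\nabla u|\asymp M_z(r)/r,\tag{5}$$
*and $c_\eta r^{k+\eta}\le M_z(r)\le C_\eta r^{k-\eta}$ for every $\eta>0$.*

*Proof.* Take $z_j\in K$ and $r_j\to0$, and let $u_j$ be the rescaled functions. They solve the equation with $\mu_j=\lambda_*r_j^p\to0$ on balls exhausting $\mathbb R^N$, and $u_j(e)=1$.

By (2) in $W\cap B_R$ and by symmetry, $\int_{B_R}|u_j|^{1/(2\beta)}$ is bounded for each fixed $R\geq2$. By (E2) and (E3), a subsequence converges in $C^1_{\rm loc}$. The limit is $p$-harmonic, is nonnegative in $W$, vanishes on $\partial W$, and equals $1$ at $e$. By (E1) and the uniqueness above, it is $h$.

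Now (5) follows because $\nabla h\neq0$ off $Z$ and $u$ vanishes on the reflecting hyperplanes. The power bounds follow by iterating $M_z(tr)/M_z(r)\to t^k$, which holds uniformly for $t\in[1/2,1]$ and $z\in K$. ∎

For vectors or scalars $\xi,\zeta$, and numbers $a,b\ge0$, put
$$D(\xi,\zeta)=|\xi+\zeta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot\zeta,\qquad\Phi(a,b)=(a+b)^{p-2}b^2.$$
Taylor's formula gives the standard estimate $D(\xi,\zeta)\asymp\Phi(|\xi|,|\zeta|)$. Since $J(u)=0$ and $J'(u)=0$,
$$J(u+v)=\int_\Omega\big(D(\nabla u,\nabla v)-\lambda_*D(u,v)\big).\tag{6}$$

The next lemma is the counterpart of [MR, Lemma 2].

**Lemma 7.** *There are exponents $p<q<s<2$ with the following property. Let $z\in Z\cap\Omega$. Let $\varphi$ be smooth, equal to $1$ near $z$, and supported in a sufficiently small ball about $z$. Then, for small $|t|$,*
$$J(u+t\varphi)\le C|t|^s-c|t|^q,$$
*with $c,C>0$ independent of $t$.*

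*Proof.* By (4), we can choose $\eta>0$ and $s$ so that
$$q:=p+\frac2{k-\eta}<s<\min\Big\{2,\ p+\frac2{k-1+\eta}\Big\}.$$
Since $p<s<2$, we have $\Phi(a,b)\le a^{p-s}b^s$. Lemma 6 therefore gives
$$\int D(\nabla u,t\nabla\varphi)\le C|t|^s\int_{\operatorname{supp}\varphi}|\nabla u|^{p-s}\le C|t|^s\int_0^1r^{1-(k-1+\eta)(s-p)}\,dr\le C|t|^s.$$
On the other hand, $|u|\le Cr^{k-\eta}$ near $z$. So the set $\{\varphi=1,\ |u|\le|t|\}$ has measure at least $c|t|^{2/(k-\eta)}$. On this set $D(u,t\varphi)\ge c|t|^p$, and $D\geq0$ everywhere. Hence $\int D(u,t\varphi)\ge c|t|^q$, and (6) concludes the proof. ∎

*Proof of Theorem 1.* Since $N\ge3$, there are infinitely many disjoint small balls in $\Omega$ centred on $Z$. In each of them choose a bump as in Lemma 7, radial about the centre. These bumps are $G_m$-invariant, so Proposition 5 applies. ∎

## 4. Proof of Theorem 2

Let $2<p\le N-1$. Now $t\mapsto J(u+t\varphi)$ is $C^2$, and its second derivative at $0$ is at most
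$$p(p-1)\int\big(|\nabla u|^{p-2}|\nabla\varphi|^2-\lambda_*|u|^{p-2}\varphi^2\big).\tag{7}$$
We make this negative by replacing the high-order zero of $u$ with an approximate high-order pole. The pole is produced inside a small room by feeding the room through $2m$ thin pipes.

For $0<\kappa<1/10$ and $\varepsilon>0$ put
$$Q=W\cap B_1,\quad x_*=\kappa e,\quad L=\{te:t\ge\kappa\},\quad Q_\varepsilon=\{x\in Q:\operatorname{dist}(x,L)>\varepsilon\}.$$
Call $v\in W^{1,p}(Q_\varepsilon)$ *$\mu$-admissible* if:

- $v$ is a positive solution of $-\Delta_pv=\mu v^{p-1}$ in $Q_\varepsilon$;
- $\chi v\in W_0^{1,p}(Q_\varepsilon)$ for all $\chi\in C_c^\infty(\mathbb R^N\setminus\overline B(x_*,\varepsilon))$.

The extension of such a $v$ by zero is a subsolution outside $\overline B(x_*,\varepsilon)$. To see this, test with $\chi\min\{v/t,1\}$ for $\chi\geq0$ and let $t\downarrow0$.

**Lemma 8.** *There is $m=m(N,p)$ with the following property. For every $\mu_0\in(0,1]$ there is $\kappa$ such that, for all sufficiently small $\varepsilon$, all $\mu\in[\mu_0,1]$ and every $\mu$-admissible $v$, some $\varphi\in C_c^\infty(B_1\cap\{\operatorname{dist}(\cdot,L)>\varepsilon\})$ satisfies*
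$$\int_Q|\nabla v|^{p-2}|\nabla\varphi|^2<\mu_0\int_Qv^{p-2}\varphi^2.\tag{8}$$

*Proof.* **Step 1: choice of $m$ and $\kappa$.** Let $V\ge0$ be any subsolution in $\mathbb R^N\setminus\{x_*\}$, with $\mu\le1$, that is positive in $Q\setminus\{x_*\}$ and zero outside $Q$. Put $H(t)=\operatorname{ess\,sup}_{|x|\ge t}V$.

The wedge occupies a fraction at most $C(N)/m$ of any ball $B(x,|x|/4)$. So (E2) gives $H(2t)\le C(N,p)m^{-1}H(t)$ for $t\ge2\kappa$. Fix $m$ so large that this factor is at most $2^{-(N+1)/(p-2)}$.

Fix $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. By (E2), Hölder's inequality and iteration,
$$\int|\nabla V|^{p-2}|\nabla\eta|^2\le CH(1/4)^{p-2}\le C\kappa^{N+1}H(2\kappa)^{p-2}.$$
Since $H(4\kappa)<H(2\kappa)$, the number $H(2\kappa)$ is the supremum of $V$ over $2\kappa\le|x|\le4\kappa$. Put $A=\{3\kappa/2<|x|<5\kappa\}$. Then (E2) with $s=p-2$ gives
$$\int_AV^{p-2}\ge c\kappa^NH(2\kappa)^{p-2}.$$
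The constants depend only on $N$ and $p$. We can therefore fix $\kappa$ so that, for every such $V$,
$$\int|\nabla V|^{p-2}|\nabla\eta|^2<\mu_0\int_AV^{p-2}.\tag{9}$$

**Step 2: the limit $\varepsilon\to0$.** Suppose the assertion fails for $\mu_j$-admissible functions $v_j$, with $\varepsilon_j\to0$ and $\mu_j\to\mu$. Choose $b$ with $B(x_*,4b)\subset Q$. Assume $\varepsilon_j<b$, and normalize $v_j(x_*-2be)=1$. By (E1), $v_j\le C$ on the hemisphere $\{x_*+2b\nu:|\nu|=1,\ \nu\cdot e\le0\}$.

Given $x\in Q_{\varepsilon_j}$, let $\nu$ be the unit vector pointing from the nearest point of $L$ to $x$. Then $\nu\cdot e\le0$ and $(x-x_*)\cdot\nu=\operatorname{dist}(x,L)$. The convex set $\{y\in Q:(y-x_*)\cdot\nu>\varepsilon_j\}$ lies in $Q_{\varepsilon_j}$. It contains both $x$ and $B(x_*+2b\nu,b)$. By (2),
$$v_j(x)\le C\min\{\operatorname{dist}(x,\partial Q),\ \operatorname{dist}(x,L)-\varepsilon_j\}^{-\beta}.$$
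So $\int v_j^{1/(2\beta)}$ is bounded. By (E2), the $v_j$ are bounded in $L^\infty$ and in $W^{1,p}$ locally in $\mathbb R^N\setminus\{x_*\}$.

By (E3), a subsequence converges in $C^1_{\rm loc}(Q\setminus L)$. Call the limit $V$ and extend it by zero. Vitali's theorem gives
$$v_j\to V,\quad\nabla v_j\to\nabla V\qquad\text{in }L^s_{\rm loc}(\mathbb R^N\setminus\{x_*\})\text{ for all }s<p.\tag{10}$$
Thus $V\in W^{1,p}_{\rm loc}(\mathbb R^N\setminus\{x_*\})$ is a subsolution there, and it is a solution in $Q\setminus L$.

Since $p\le N-1$, a segment has zero $p$-capacity. So there are $\zeta_i\in C_c^\infty(\mathbb R^N;[0,1])$, equal to $1$ near $L\cap\overline B_1$, with $\zeta_i\to0$ in $W^{1,p}$. Multiplying test functions by $1-\zeta_i$ shows that $V$ is a solution in $Q\setminus\{x_*\}$. It is positive there by (E1). Hence (9) holds.

**Step 3: cutting off the pipe.** Let $\gamma=(N-p)/(p-1)$. The function $V$ is $p$-superharmonic in $\{\delta<|x-x_*|<3b\}$. Compare it there with multiples of the $p$-harmonic function $|x-x_*|^{-\gamma}-(3b)^{-\gamma}$, and evaluate at $x_*-2be$. This gives $\min_{|x-x_*|=\delta}V\le C\delta^{-\gamma}$. By (E1) and (E3), $|\nabla V|\le C|x-x_*|^{-\gamma-1}$ near $x_*$.

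Let $\chi_\delta$ be a smooth function that vanishes on $B(x_*,\delta)$, equals $1$ outside $B(x_*,2\delta)$, and satisfies $|\nabla\chi_\delta|\le C/\delta$. Then
$$\int|\nabla V|^{p-2}|\nabla\chi_\delta|^2\le C\delta^{N-2-(\gamma+1)(p-2)}=C\delta^\gamma.$$
By (9), the pair $(V,\eta\chi_\delta)$ satisfies (8) for small $\delta$. By Hölder's inequality, so does $(V,\varphi)$ with $\varphi=\eta\chi_\delta(1-\zeta_i)$ and $i$ large. By (10), so does $(v_j,\varphi)$ for large $j$. Since $\operatorname{supp}\varphi$ has positive distance from $L$, this contradicts the choice of $v_j$. ∎

*Proof of Theorem 2.* Take $m$ from Lemma 8, and put
$$\lambda_-=\lambda_1(Q),\qquad\lambda_+=\lambda_1(Q\cap\{x_N<0\}).$$
Choose disjoint closed balls $\overline B(z_j,s_j)\subset B_1\cap\{x_N>0\}$ that converge to the point $(0,\dots,0,1)$, with $z_j\in Z$ and $\lambda_+s_j^p\le1$.

For each $j$, take $\kappa_j,\varepsilon_j$ from Lemma 8 with $\mu_0=\lambda_-s_j^p$, and let $L_j$ be the corresponding ray. We take $\varepsilon_j$ so small that the closed $\varepsilon_j$-neighbourhood of $L_j$ lies in $W$. Define
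$$P_j=\{x\in\overline B_1:\operatorname{dist}(x,L_j)=\varepsilon_j,\ x\cdot e\ge\kappa_j\},$$
$$K_j=G_mP_j\ \cup\ \{x\in\partial B_1:\operatorname{dist}(x,G_mL_j)\ge\varepsilon_j\}.$$
Thus $K_j$ is a sphere with $2m$ holes, from each of which an open-ended pipe leads inward. The set
$$\Omega=B_1\setminus\bigcup_j(z_j+s_jK_j)$$
is a bounded $G_m$-invariant domain. Domain monotonicity gives $\lambda_-\le\lambda_*\le\lambda_+$.

The restriction of $u(z_j+s_j\,\cdot)$ to the corresponding set $Q_{\varepsilon_j}$ is $\lambda_*s_j^p$-admissible. Take $\varphi$ from Lemma 8, restrict it to $\overline W$, extend it by even reflections, and scale back. We obtain a $G_m$-invariant Lipschitz function $\varphi_j$, with compact support in $\Omega\cap B(z_j,s_j)$, for which (7) is negative. Proposition 5 applies. ∎

## 5. Proof of Theorem 3

In the plane the axis is a single point, so there is no room for infinitely many disjoint bumps centred on it. Instead we use Lemma 7 at infinitely many scales, and separate the scales by slits on the nodal lines of $u$.

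### The domain

Fix $1<p<2$ and $m$ satisfying (1). Choose a bounded domain $\omega\subset W$ with $\omega\cap B_1=W\cap B_1$ whose boundary is smooth except at $0$. Let $u$ be its first eigenfunction, extended by odd reflections. Lemmas 6 and 7 apply to $u$ in the domain $B_1\cup G_m\omega$. Write $M(r)=u(re)$.

Away from $0$, the function $u|_\omega$ is $C^1$ up to $\partial\omega$, with $\nabla u\neq0$ on $\partial\omega$ [Lb, Va]. Together with (5), this gives a smooth domain $U\Subset\omega$ such that
$$\lambda_*u^p\le\tfrac14|\nabla u|^p\quad\text{in }\omega\setminus U.\tag{11}$$

We shall fix radii $0<\rho<R<1$. We take $R$ so small that $B_R$ misses $U$, that (5) holds in $B_R$, and that $M(r)\ge4M(r/2)$ for $r\le R$. The last requirement can be met because $k>2$. Put
$$r_j=2^{-j}R,\quad A_j=\{r_{j+1}\le|x|\le r_j\},\quad M_j=M(r_j),\quad E_j=r_j^{2-p}M_j^p.$$
By Lemma 6, $M(|x|)\asymp M_j$ on $A_j$. Both $E_j$ and $M_j/r_j$ decrease geometrically.

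For an infinite set $\mathcal N$ of indices $n$ with $r_n<\rho/2$, define
$$\Omega=G_m\omega\ \cup\ \Big(B_\rho\setminus\Big(\{0\}\cup\bigcup_{n\in\mathcal N}A_n\Big)\Big).$$
This is a bounded $G_m$-invariant domain with $\Omega\cap W=\omega$. In particular, $u$ and $\lambda_*$ do not depend on $R,\rho,\mathcal N$. Finally, put
$$\mathcal D(v)=\int_\Omega\Phi(|\nabla u|,|\nabla v|),\qquad a_+(v)=\langle v/u\rangle_U,\qquad a_-(v)=\langle v/u\rangle_{\sigma U}.$$
These functionals are continuous on $X$. By Hölder's inequality,
$$\|\nabla v\|_p^2\le\mathcal D(v)\,(\|\nabla u\|_p+\|\nabla v\|_p)^{2-p}.\tag{12}$$

### Each slit creates an energy barrier

**Lemma 9.** *One can fix $R,\rho$ and $c_0>0$, independently of $\mathcal N$, so that the following holds. If $n\in\mathcal N$, $v\in X$, $a_\pm(v)=0$ and $\mathcal D(v)\le E_n$, then*
$$J(u+v)\ge c_0\big(\mathcal D(v)-E_n/2\big).$$

*Proof.* By density, it suffices to treat $v\in X$ with $u+v\in C_c^\infty(\Omega)$, $a_\pm(v)=0$ and $\mathcal D(v)\le2E_n$. The constants below do not depend on $R,\rho,\mathcal N,n,v$.

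Let $\Psi(t)=(1+t^2)^{p/2}-1$. This function is even, convex and doubling, and $\Psi(t)\asymp\Phi(1,|t|)$. For $a,y\ge0$, $t\in\mathbb R$ and $\epsilon>0$,
$$a^{p-1}y|\Psi'(t)|\le\epsilon a^p\Psi(t)+C_\epsilon\Phi((1+|t|)a,y),\tag{13}$$
$$\Phi(a,a|t|+y)\le Ca^p\Psi(t)+C\Phi((1+|t|)a,y).\tag{14}$$
To check these, reduce to $a=1$ and fix a small $\epsilon'>0$. If $y\le\epsilon'|t|$, the first term on the right suffices. Otherwise the second does.

**Step 1: the outer region.** Fix $t\in(\rho,R)$ and let $O=\Omega\cap\{|x|>t\}$. Put $f=v/u$, which is Lipschitz on $O$, and
$$\Pi=\Phi\big((1+|f|)|\nabla u|,\,|u\nabla f|\big),\qquad b(t)=\int_{|x|=t}|u||\nabla u|^{p-1}\Psi(f).$$
For Lipschitz $G$, the equation for $u$ gives
$$\Big|\int_O\big(|\nabla u|^{p-2}\nabla u\cdot\nabla(uG)-\lambda_*|u|^pG\big)\Big|\le\int_{|x|=t}|u||\nabla u|^{p-1}|G|.\tag{15}$$
Picone's identity [AH], which can be checked by expanding, reads
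$$D(\nabla u,\nabla v)=D\big((1+f)\nabla u,\,u\nabla f\big)+|\nabla u|^{p-2}\nabla u\cdot\nabla\big(uD(1,f)\big).$$
Also $D(u,v)=|u|^pD(1,f)$. So (15) with $G=D(1,f)$ yields
$$\int_O\big(D(\nabla u,\nabla v)-\lambda_*D(u,v)\big)\ge c\int_O\Pi-Cb(t).\tag{16}$$
Next use (15) with $G=\Psi(f)$, and absorb terms by (11) and (13). This gives
$$\int_O|\nabla u|^p\Psi(f)\le C\int_O\Pi+Cb(t)+C\int_{G_mU}\Psi(f).\tag{17}$$

To bound the last term, let $\tilde\Psi(s)=\Psi(s)\operatorname{sgn}s$, and choose $l$ with $\tilde\Psi(l)=\langle\tilde\Psi(f)\rangle_U$. Convexity and doubling give $\Psi(f-l)\le C|\tilde\Psi(f)-\tilde\Psi(l)|$. Since $\langle f\rangle_U=0$, Jensen's inequality gives $\Psi(l)\le\langle\Psi(f-l)\rangle_U$. The $L^1$ Poincaré inequality therefore implies
$$\int_U\Psi(f)\le C\int_U|\Psi'(f)||\nabla f|.$$
On $U$, the function $u$ is bounded below and $|\nabla u|$ is bounded. So (13) with $a=1$ gives $\int_U\Psi(f)\le C\int_U\Pi$. The same holds on every copy of $U$, because $a_\pm(v)=0$ and $v\in X$.

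Since $\nabla v=f\nabla u+u\nabla f$, inequalities (14) and (17) now give
$$\int_O\Phi(|\nabla u|,|\nabla v|)\le C\int_O\Pi+Cb(t).$$
Combining this with (16) and (6), we obtain
$$J(u+v)\ge c\,\mathcal D(v)-Cb(t)-C\int_{B_R}\Phi(|u|,|v|).\tag{18}$$

**Step 2: choice of $t$.** On the circle $|x|=t$, the function $v$ vanishes at the zeros of $u$. Consider a point of this circle at angular distance $\vartheta$ from the nearest such zero. By (5), $|u|\asymp M(t)\vartheta$ there. Integrating along the arc and using Jensen's inequality,
$$\vartheta\,\Psi(f)\le C\int_0^{2\pi}\Psi\big(t|\nabla v|/M(t)\big)\,d\theta.$$
Hence $b(t)\le Ct\int_{|x|=t}\Phi(|\nabla u|,|\nabla v|)$, and so $\int_\rho^Rb(t)\,dt/t\le C\mathcal D(v)$. We can therefore choose $t$ with
$$b(t)\le C\mathcal D(v)/\log(R/\rho).\tag{19}$$

**Step 3: the last term in (18).** We have $|\nabla v|^p\le C|\nabla u|^p+C\Phi(|\nabla u|,|\nabla v|)$, so $\int_{B_{r_n}}|\nabla v|^p\le CE_n$. Since $n\in\mathcal N$, the function $v$ vanishes on the nodal segments of $u$ in $A_n$. Poincaré's inequality for functions vanishing on a segment gives
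$$\int_{B_{r_n}}\Phi(|u|,|v|)\le\int_{B_{r_n}}|v|^p\le Cr_n^pE_n.$$
Write $\bar v_j=\langle v\rangle_{A_j}$. The last bound also gives $|\bar v_n|\le CM_n$.

For $0\le j<n$, the Poincaré inequality for the convex doubling function $\Psi$ gives
$$\Big\langle\Psi\Big(\frac{v-\bar v_{j+1}}{M_j}\Big)\Big\rangle_{A_j}\le C\Big\langle\Psi\Big(\frac{r_j|\nabla v|}{M_j}\Big)\Big\rangle_{A_j\cup A_{j+1}}\le C\frac{E_n}{E_j}.\tag{20}$$
Since $E_n\le E_j$, Jensen's inequality yields
$$|\bar v_j-\bar v_{j+1}|\le CM_j(E_n/E_j)^{1/2}=CE_n^{1/2}(M_j/r_j)^{1-p/2}.$$
Summing a geometric series gives $|\bar v_j|\le CM_j(E_n/E_j)^{1/2}$. By (20) again, $\langle\Psi(v/M_j)\rangle_{A_j}\le CE_n/E_j$.

On $A_j$, (5) implies
$$\Phi(|u|,|v|)\le CM_j^p|\sin m\theta|^{p-2}\Psi(v/M_j),$$
and $|\sin m\theta|^{p-2}$ is integrable. On each circle in $A_j$, the maximum of $\Psi(v/M_j)$ is at most a constant times the mean of $\Psi(v/M_j)+\Psi(r_j|\nabla v|/M_j)$. Therefore
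$$\int_{A_j}\Phi(|u|,|v|)\le CM_j^pr_j^2E_n/E_j=Cr_j^pE_n.$$
Summing over $j$, we get $\int_{B_R}\Phi(|u|,|v|)\le CR^pE_n$.

Insert this and (19) into (18). The lemma follows on taking first $R$ and then $\rho/R$ small. ∎

### Paths of negative energy

For $|s|\le1/2$ let $w_s=u+s|u|\in X$. It equals $(1\pm s)u$ on $\{\pm u>0\}$, so $J(w_s)=0$.

Let $\psi\ge0$ be a nonzero smooth radial function supported in $\{\rho/2<|x|<\rho\}$. On that annulus $|\nabla u|$ is bounded below. Expanding around $w_s$ and integrating by parts in each sector gives
$$J(w_s+s\psi)\le-ps\big[(1+s)^{p-1}-(1-s)^{p-1}\big]\int_{\{u=0\}}|\nabla u|^{p-1}\psi\,d\mathcal H^1+Cs^2\int|\nabla\psi|^2.$$
After replacing $\psi$ by a small multiple, we have $J(w_s+s\psi)\le-2c_1s^2$ for some $c_1>0$.

Let $v\in C_c^\infty(B_{\rho/2})$ with $\|\nabla v\|_p\le1$. The parts of $J$ over $\{u>0\}$ and $\{u<0\}$ are $p$-homogeneous, are Lipschitz on bounded sets, and vanish at $u$. It follows that $|J(w_s+v)-J(u+v)|\le C|s|\|\nabla v\|_p$. Since $v$ and $\psi$ have disjoint supports, Young's inequality gives
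$$J(w_s+s\psi+v)\le-c_1s^2+C_1\|\nabla v\|_p^2+J(u+v).\tag{21}$$
The constants $c_1,C_1$ do not depend on $\mathcal N$.

We now choose $\mathcal N$ inductively, starting from any $n$ with $r_n<\rho/2$. Given $n\in\mathcal N$, Lemma 7, in which $q<2$, provides a radial $v_n\in C_c^\infty(B_{r_{n+1}})$ with
$$\|\nabla v_n\|_p<1,\qquad\mathcal D(v_n)<E_n,\qquad J(u+v_n)<-C_1\|\nabla v_n\|_p^2.$$
A point has zero $p$-capacity, so a radial cutoff makes $v_n$ vanish near $0$ while preserving these strict inequalities. Choose the next element $n'>n$ of $\mathcal N$ so that $\overline B_{r_{n'}}$ misses $\operatorname{supp}v_n$. This completes the definition of $\Omega$, and every $v_n$ lies in $X$.

By (21), the paths
$$\gamma_n(s)=w_s+s\psi+v_n,\qquad|s|\le1/2,$$
lie in $P=\{w\in X:J(w)<0\}$. Their endpoints satisfy $\mathcal R\le\lambda_*-c_2$, with $c_2>0$ independent of $n$. For the linear functional $\ell=a_+-a_-$ we have $\ell(\gamma_n(s))=2s$.

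### Conclusion

For $n\in\mathcal N$ let
$$Y_n=P\cap\{t(u+v):t>0,\ v\in X,\ a_\pm(v)=0,\ \mathcal D(v)\le E_n\}.$$
This set contains $\gamma_n(0)$ and has three further properties.

- It is closed in $P$. Indeed, if $w=t(u+v)$ then $t=a_+(w)$, and the functions $v$ are bounded by (12).
- It is relatively open in $P\cap\ker\ell$, since Lemma 9 excludes $\mathcal D(v)=E_n$.
- We have $\inf_{Y_n}\mathcal R\to\lambda_*$ as $n\to\infty$, by Lemma 9 and (12).

Suppose that $[a,\lambda_*)$ contains no eigenvalue, for some $a\in(\lambda_*-c_2,\lambda_*)$. Choose $n\in\mathcal N$ with $\mathcal R>a$ on $Y_n$, and apply Lemma 4 to the image of $\gamma_n$. On the rectangle $[-\frac12,\frac12]\times[0,1]$ define
$$F(s,t)=\ell(\Gamma_t\gamma_n(s)),\qquad S=\{(s,t):\Gamma_t\gamma_n(s)\in Y_n\}.$$
The set $S$ is compact and relatively open in $F^{-1}(0)$. It misses the three sides $s=\pm\frac12$ and $t=1$, where $\mathcal R<a$.

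Choose a relatively open neighbourhood $\mathcal O$ of $S$ whose closure misses these three sides and all other zeros of $F$. By homotopy invariance, the Brouwer degree of $F(\cdot,t)$ on $\{s:(s,t)\in\mathcal O\}$ does not depend on $t$. At $t=0$ it equals $1$, because $F(s,0)=2s$ and $(0,0)\in S$. At $t=1$ it equals $0$.

This contradiction shows that eigenvalues accumulate from below at $\lambda_*\in\Sigma_p(\Omega)$. ∎
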